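\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\I}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\nh}{\nabla^{\mathrm{h}}}
\newcommand{\nv}{\nabla^{\mathrm{v}}}
\newcommand{\divh}{\operatorname{div}^{\mathrm{h}}}
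\newcommand{\divv}{\operatorname{div}^{\mathrm{v}}}
\DeclareMathOperator{\dist}{dist}

\title[Ray transform and local rigidity in higher rank]{Injectivity of the ray transform and local rigidity of closed locally symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g_0)$ be a closed irreducible locally symmetric space of noncompact type and rank at least two. We prove that a Riemannian metric close to $g_0$ with the same marked length spectrum is isometric to $g_0$. We also prove that a metric close to $g_0$ without conjugate points is locally symmetric. No curvature condition is placed on the perturbed metric. Both results come from a stability estimate for the ray transform over closed geodesics, which also gives the kernel of this transform on symmetric $m$-tensor fields for every $m$. The estimate is obtained by splitting a tensor field into solenoidal and potential parts along the flats of $M$, one frequency at a time.
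\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with trivial center, no compact factors and real rank $r\ge 2$. Let $K$ be a maximal compact subgroup, and let $\Gamma\subset G$ be a torsion free, cocompact, irreducible lattice. Throughout the article,
\[
\tM=G/K,\qquad M=\Gamma\backslash G/K,\qquad n=\dim M\ge 4,
\]
and $g_0$ is a $G$-invariant metric on $\tM$ or its quotient on $M$. Up to finite covers, these are all the closed irreducible locally symmetric spaces of noncompact type and higher rank.

The \emph{marked length spectrum} of a smooth Riemannian metric $g$ on $M$ is the function
\[
L_g(\gamma)=\min_{p\in\tM}d_g(p,\gamma p),\qquad \gamma\in\Gamma\setminus\{1\}.
\]
It records the least length of a closed curve in each free homotopy class. Its variation is governed by the \emph{ray transform}. For a symmetric $m$-tensor field $f$ and a unit speed closed $g_0$-geodesic $\sigma$ of length $\ell$, this is
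\begin{equation}\label{eq:ray}
If(\sigma)=\frac1\ell\int_0^\ell f_{i_1\dots i_m}(\sigma(t))\,\dot\sigma^{i_1}(t)\cdots\dot\sigma^{i_m}(t)\,dt .
\end{equation}

Burns and Katok \cite{BK} asked whether $L_g$ determines a negatively curved metric. For surfaces this was proved by Otal \cite{Otal} and Croke \cite{Croke}, and it was extended to Anosov surfaces in \cite{GLP}. Hamenst\"adt \cite{Ham}, using \cite{BCG}, proved it when one of the two metrics is locally symmetric of rank one. Guillarmou and Lefeuvre \cite{GL} proved local rigidity near every nonpositively curved metric with Anosov geodesic flow. The linear statement behind their theorem is that the kernel of $I$ consists of potential tensor fields. In negative curvature it is due to Guillemin and Kazhdan \cite{GK} for surfaces and to Croke and Sharafutdinov \cite{CSh} in all dimensions. These proofs begin with the Liv\v sic theorem for Anosov flows. The geodesic flow of our $g_0$ is not Anosov, and is not even ergodic.

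In higher rank there are strong rigidity theorems among nonpositively curved metrics, see \cite{CEK}. In fact, by results of Gromov \cite{BGS} and Eberlein \cite{Eb83}, every nonpositively curved metric on $M$ is locally symmetric. Watkins \cite{Wat} extended this to metrics without focal points. So these theorems do not apply to any perturbation of $g_0$ that is not itself locally symmetric. They also lead to the question whether the absence of conjugate points already forces a metric on $M$ to be locally symmetric. For tori, the corresponding statement is the theorem of Hopf \cite{Hopf} and Burago and Ivanov \cite{BI}.

As far as we know, both the length problem and the conjugate point problem on $M$ have been open even for metrics near $g_0$, and the kernel of $I$ on tensor fields of arbitrary rank has not been determined. We prove the following.
\begin{itemize}
\item If $g$ is close to $g_0$ and $L_g=L_{g_0}$, then $g$ is isometric to $g_0$. This holds with a H\"older stability estimate, see Theorem \ref{th:length}.
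\item If $g$ is close to $g_0$ and has no conjugate points, then $g$ is locally symmetric, see Theorem \ref{th:conjugate}.
\item For every $m$, the kernel of $I$ consists of the potential tensor fields. Moreover, if $If(\sigma)$ depends only on the free homotopy class of $\sigma$, then $f$ is the sum of a potential field and a parallel field, see Theorem \ref{th:kernel}.
\end{itemize}
Closeness is measured in a $C^N$ norm with $N$ finite.

Our starting point is the method of Mishra and Sahoo \cite{MS} for integral moment transforms in Euclidean space, which builds on \cite[Chapter 2]{Sh}. They split the Fourier transform of a tensor field into a solenoidal and a potential part at each frequency $\lambda$. They observe that the splitting is rational in $\lambda$, with a power of $|\lambda|$ as denominator, and they show that the data annihilate the solenoidal part. We run this argument on the closed flats of $M$. Once the denominator is cleared, the conclusion is a \emph{differential} equation along the flat. It therefore passes by density from the closed flats to all flats. Averaging the flats against a test function gives a Schwartz tensor field on $\Rb^r$, to which the same splitting applies again. This replaces the Liv\v sic theorem. As in \cite{MS}, derivatives in the direction variable are expressed through integral moments.

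Several other ideas are borrowed. The density of closed flats is due to Mostow \cite{Mos}, and we prove the quantitative form we need. Comparing the forward and backward solutions of a transport equation and then using elliptic regularity is the method of Katok and Spatzier \cite{KS}. Their cocycle rigidity theorem is close to the case $m=1$ of Lemmas \ref{lem:ray} and \ref{lem:transport}. The Pestov identity is used as in \cite{CSh}, with an added cutoff near the singular directions. Passing from a linear estimate to local rigidity by gauge fixing and interpolation follows \cite{CDS,GL}. The study of displacement functions of metrics without conjugate points goes back to \cite{CSc,IK}.

Section \ref{sec:notation} fixes notation and states the known results we use. Section \ref{sec:decomposition} carries out the decomposition along flats. Section \ref{sec:kernel} contains the stability estimate and the description of the kernel of $I$. The two rigidity theorems are proved in Section \ref{sec:rigidity}.

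\section{Definitions and notation}\label{sec:notation}

Our general references are \cite{Sh} for tensor fields and \cite{Eb96} for symmetric spaces. The letters $C,c,\theta$ denote positive constants that depend only on $(M,g_0)$, on $m$ and on auxiliary choices fixed in the text. They may change from line to line. Tensor fields on $M$ are real and smooth.

\subsection{Some differential operators}
We identify a symmetric $m$-tensor $T$ with the homogeneous polynomial $T(\xi)=\langle T,\xi^{\otimes m}\rangle$, and put $|T|=\max_{|\xi|=1}|T(\xi)|$. A symmetric tensor field on $M$ is thus a function on $TM$. The symmetrized covariant derivative $\d$ then acts as the geodesic vector field $X$. We write $\delta$ for the divergence. A field $f$ is \emph{solenoidal} if $\delta f=0$ and \emph{potential} if $f=\d v$. Following \cite{MS}, it is \emph{$k$-potential} if $f=\d^kv$. Since $\delta\d$ is elliptic, every $f$ has a smooth decomposition
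\begin{equation}\label{eq:helmholtz}
f=f^s+\d v,\qquad \delta f^s=0,
\end{equation}
see \cite{CSh}. For $m=0$ we put $f^s=f$ and $\d v=0$. Clearly $I(\d v)=0$.

Let $\nh$ and $\nv$ be the horizontal and vertical gradients on $TM$, and let $\divh$ and $\divv$ be the corresponding divergences. For compactly supported $C^1$ fields, both divergences have integral zero over $TM$. Also $\divh\nv f=m\,\delta f$. For real $u\in C^2$, the Pestov identity \cite[Section 4.4]{Sh} at a tangent vector $\xi$ reads
\begin{equation}\label{eq:pestov}
2\langle\nh u,\nv Xu\rangle=|\nh u|^2+\divh V+\divv(Xu\,\nh u)-\langle R(\nv u,\xi)\xi,\nv u\rangle,
\end{equation}
where $V=\langle\nh u,\nv u\rangle\xi-Xu\,\nv u$. The curvature of $g_0$ is nonpositive, so the last term, with its sign, is nonnegative.

\subsection{Some properties of flats}
Let $\gf=\mathfrak k\oplus\pp$ be the Cartan decomposition, and identify $\pp$ with the tangent space of $\tM$ at the base point. Fix a maximal abelian subspace $\af\subset\pp$. It is a Euclidean space of dimension $r$. Let $\Sigma$ be the set of roots, regarded also as vectors of $\af$. Fix an open Weyl chamber $\af^+$, with positive roots $\Sigma^+$. Put $A=\exp\af$, let $K_0$ be the centralizer of $\af$ in $K$, and let $U^\pm$ be the unipotent groups defined by $\pm\Sigma^+$. For $0\ne a\in\af$ put
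\[
\hat a=a/|a|,\qquad \omega(a)=\min_{\alpha\in\Sigma}|\alpha(\hat a)| .
\]
The vector $a$ is \emph{regular} if $\omega(a)>0$. An element commuting with $k_0\exp a$, where $k_0\in K_0$, also commutes with its hyperbolic part $\exp a$. Hence
\begin{equation}\label{eq:centralizer}
Z_G(k_0\exp a)\subset K_0A\qquad\text{for regular }a .
\end{equation}

Let $Y=\Gamma\backslash G$, with its invariant probability measure and the metric induced by a left invariant metric on $G$. Elements of $\gf$ act on $Y$ as skew-adjoint vector fields, and we write $X_\xi$ for the field given by $\xi\in\af$. The map $(\Gamma z,\xi)\mapsto z_*\xi$ identifies $(Y/K_0)\times\af^+$ with an open subset of $TM$, the set of regular vectors. On this set $X=X_\xi$.

To a symmetric $m$-tensor field $f$ we attach the $K_0$-invariant function
\[
F:Y\to S^m(\af),\qquad F(\Gamma z)(\xi)=f(z_*\xi).
\]
For $y=\Gamma z$ and $x\in\af$ put $F_y(x)=F(y\exp x)$. This is a tensor field on $\af$, namely the pull-back of $f$ to the flat $x\mapsto z\exp(x)K$. Flats are totally geodesic, so the pull-back commutes with $\d$.

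The polynomial $\xi\mapsto\int_Yf(z_*\xi)\,d(\Gamma z)$ on $\pp$ is $K$-invariant. It defines a $G$-invariant, hence parallel, tensor field $\bar f$. This field is determined by $\bar f|_\af=\int_YF$, and it vanishes when $f$ is potential.

For $y=\Gamma z$ consider the group $\Gamma_z=\Gamma\cap zK_0Az^{-1}$ and the homomorphism $zk_0\exp(a)z^{-1}\mapsto a$ from $\Gamma_z$ to $\af$. Such an element moves the point $zK$ by the distance $|a|$. As $\Gamma$ acts freely and cocompactly, the homomorphism is injective, and its nonzero values satisfy $|a|\ge c$. We denote its image by $\Lambda_y$ and the preimage of $a$ by $\gamma_a$. If $a$ is regular, then $\Gamma_z$ is the centralizer of $\gamma_a$ in $\Gamma$, by \eqref{eq:centralizer}.

We call $y$ \emph{periodic} if $\Tb_y=\af/\Lambda_y$ is compact, and we then put $D_y=\max\{1,\operatorname{diam}\Tb_y\}$. The torus $\Tb_y$ carries its probability measure $dx$, and
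\[
F_y(x)=\sum_{\lambda\in\Lambda_y^*}\widehat F_y(\lambda)e^{\I\langle\lambda,x\rangle},\qquad
\Lambda_y^*=\{\lambda\in\af:\langle\lambda,\Lambda_y\rangle\subset2\pi\Zb\}.
\]
For $0\ne a\in\Lambda_y$ and $x\in\af$, the curve $\sigma_{x,a}(t)=\Gamma z\exp(x+t\hat a)K$ is a closed geodesic in the class of $\gamma_a$. Its length is $|a|=L_{g_0}(\gamma_a)$, and
\begin{equation}\label{eq:slice}
If(\sigma_{x,a})=\sum_{\lambda\in\Lambda_y^*,\ \lambda\perp a}\widehat F_y(\lambda)(\hat a)\,e^{\I\langle\lambda,x\rangle}.
\end{equation}

Every point of $\af$ is within $D_y$ of $\Lambda_y$. So $\Lambda_y$ contains linearly independent vectors $e_1,\dots,e_r$ of length at most $CD_y$. A frequency $\lambda$ is determined by the integers $\langle\lambda,e_i\rangle/2\pi$, and therefore
\begin{equation}\label{eq:count}
\#\{\lambda\in\Lambda_y^*:|\lambda|\le R\}\le C(D_yR)^r\qquad\text{for }R\ge1 .
\end{equation}

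We will use two elementary facts. First, fix a Schwartz function $\vartheta$ on $\af$ with integral one whose Fourier transform is supported in the unit ball, and put $\vartheta_R=R^r\vartheta(R\,\cdot)$. For a bounded Lipschitz function $W$ on $\af$,
\begin{equation}\label{eq:smooth}
\sup|W*\vartheta_R-W|\le CR^{-1}\operatorname{Lip}(W).
\end{equation}
Second, let $B$ be a ball of fixed radius, centered at a unit vector, in a Euclidean space of dimension at most $r$. All norms on symmetric $m$-tensors are equivalent. Hence there is $c_1>0$, depending only on the radius, $m$ and $r$, such that
\begin{equation}\label{eq:net}
|T|\le C\sup_{\xi\in B'}|T(\xi)|\qquad\text{for every $c_1$-dense subset }B'\subset B .
\end{equation}

Irreducibility of $\Gamma$ enters only through the following known result.

\begin{theorem}[Exponential mixing]\label{th:mixing}
There is an integer $s\ge1$ such that, for all $\psi\in C^\infty(Y)$ with $\int_Y\psi=0$ and all $x\in\af$,
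\[
\|\psi(\,\cdot\,\exp x)\|_{H^{-s}(Y)}\le Ce^{-c|x|}\|\psi\|_{H^s(Y)} .
\]
\end{theorem}

This is the decay of matrix coefficients in \cite[Section 3]{KM}. Its hypothesis is that no simple factor of $G$ has almost invariant vectors in the orthogonal complement of the constants in $L^2(Y)$. This strong spectral gap holds for every irreducible lattice in $G$, see \cite[Section 1]{KeS}. For simple $G$ it follows from property (T).

\section{Decomposition results along flats}\label{sec:decomposition}

Let $0\ne\lambda\in\af$. Every $T\in S^m(\af)$ splits as
\begin{equation}\label{eq:split}
T(\xi)=(\Sc(\lambda)T)(\xi)+\langle\lambda,\xi\rangle\,T'(\xi),\qquad
(\Sc(\lambda)T)(\xi)=T\Big(\xi-\frac{\langle\lambda,\xi\rangle}{|\lambda|^2}\lambda\Big),
\end{equation}
with $T'\in S^{m-1}(\af)$, because $T-\Sc(\lambda)T$ vanishes on $\lambda^\perp$. These are the solenoidal and potential parts of $T$ at the frequency $\lambda$, as in \cite[Lemma 2.6.1]{Sh} and \cite[Section 3]{MS}. The map $|\lambda|^{2m}\Sc(\lambda)$ is polynomial in $\lambda$.

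We need one more factor, since $\lambda^\perp$ contains no regular vector when $\lambda$ is parallel to a root. Let $\alpha_\lambda$ be the orthogonal projection of $\alpha$ to $\lambda^\perp$, let $\nu=2m+2\#\Sigma^+$, and put
\begin{equation}\label{eq:Q}
Q(\lambda)=|\lambda|^{2m}\prod_{\alpha\in\Sigma^+}\big(|\alpha|^2|\lambda|^2-\langle\alpha,\lambda\rangle^2\big)=|\lambda|^{\nu}\prod_{\alpha\in\Sigma^+}|\alpha_\lambda|^2 .
\end{equation}
Then $Q(\lambda)\Sc(\lambda)$ is a homogeneous polynomial of degree $\nu\ge2r$. Let $\Dc$ be the constant coefficient differential operator on $\af$ with this symbol. Through the commuting fields $X_\xi$ it also acts on functions $Y\to S^m(\af)$, and $(\Dc F)_y=\Dc(F_y)$.

The next definition says that $If$ is nearly constant on families of parallel closed geodesics.

\begin{definition}[$\eta$-balanced tensor fields]\label{def:balanced}
Let $\eta\ge0$. A symmetric $m$-tensor field $f$ is $\eta$-balanced if, for every periodic $y$ and every regular $a\in\Lambda_y$,
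\[
\int_{\Tb_y}\big|If(\sigma_{x,a})-\widehat F_y(0)(\hat a)\big|\,dx\le\eta\,D_y^{r+1}\frac{|a|}{\omega(a)} .
\]
\end{definition}

By \eqref{eq:slice}, the number $\widehat F_y(0)(\hat a)$ is the mean of $If(\sigma_{x,a})$ over $x$. We will show that $\Dc F$ is small on all of $Y$ for such a field. This takes two lemmas.

\begin{lemma}\label{lem:density}
There is $\kappa>0$ with the following property. For all sufficiently small $\rho>0$, every point of $Y$ is within $C\rho$ of a periodic point $y$ with $D_y\le\rho^{-\kappa}$.
\end{lemma}

\begin{proof}
We say that an element of $G$ is $O(\rho)$ if it lies within $C\rho$ of the identity. Fix $H\in\af^+$. Take a function $\vf\ge0$ of integral one, supported in the $\rho$-ball about the given point, with $\|\vf\|_{H^s}\le C\rho^{-s-\dim Y}$. Put $t=C_1\log(1/\rho)$ and $e=\exp(tH)$. If $C_1$ is large, Theorem \ref{th:mixing} gives $\int_Y\vf(ye)\vf(y)\,dy>0$. So there are a point $\Gamma z_1$ in the ball and $\gamma\in\Gamma$ with
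\[
z_1^{-1}\gamma z_1=eb,\qquad b=O(\rho).
\]

We first conjugate $eb$ into $K_0A$. For $u\in U^-$ with $|\log u|\le\rho$, write $bu=u'q$ with $u'\in U^-$ and $q\in K_0AU^+$. Both factors are $O(\rho)$ and depend continuously on $u$. Conjugation by $e$ contracts the Lie algebra of $U^-$ by a factor that tends to zero with $\rho$. Hence $u\mapsto eu'e^{-1}$ maps the ball $|\log u|\le\rho$ into itself, and it has a fixed point $u_-$. For this point, $u_-^{-1}ebu_-=eq$.

Write $q=q_0u_0$ with $q_0\in K_0A$ and $u_0\in U^+$, both $O(\rho)$, and put $w=eq_0$. In the same way, the map $u\mapsto u_0^{-1}w^{-1}uw$ has a fixed point $u_+=O(\rho)$ in $U^+$. Then $u_+^{-1}wu_0u_+=w$. With $z=z_1u_-u_+$ we obtain
\[
z^{-1}\gamma z=w=k_0\exp a,\qquad k_0\in K_0,\quad |a-tH|\le C\rho .
\]
In particular $a$ is regular. The point $y=\Gamma z$ is within $C\rho$ of the given point.

It remains to bound the diameter of $\af/\Lambda_y$. Fix a compact set $\Fc\subset G$ with $\Gamma\Fc=G$. For $x\in\af$ write $z\exp x=\beta_xd_x$ with $\beta_x\in\Gamma$ and $d_x\in\Fc$. Since $\exp x$ commutes with $w$,
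\[
\beta_x^{-1}\gamma\beta_x=d_xwd_x^{-1}\in\Gamma\cap\Fc w\Fc^{-1}.
\]
Volumes of balls in $\tM$ grow at most exponentially, so the last set has at most $\rho^{-C}$ elements. Suppose that $x$ and $x'$ give the same element. Then $\beta_{x'}\beta_x^{-1}$ commutes with $\gamma$, so it equals $\gamma_{a'}$ for some $a'\in\Lambda_y$. It follows that $d_{x'}^{-1}d_x\in K_0\exp(a'+x-x')$, whence $|a'+x-x'|\le C$. The connected space $\af/\Lambda_y$ is thus covered by at most $\rho^{-C}$ balls of radius $C$. So it is compact, with diameter at most $C\rho^{-C}$.
\end{proof}

\begin{lemma}\label{lem:frequency}
If $f$ is $\eta$-balanced and $y$ is periodic, then
\[
|Q(\lambda)\Sc(\lambda)\widehat F_y(\lambda)|\le C\eta\,D_y^{r+3}|\lambda|^{\nu+1}\qquad\text{for }0\ne\lambda\in\Lambda_y^* .
\]
\end{lemma}

\begin{proof}
Put $\mu=\min_\alpha|\alpha_\lambda|$. By \eqref{eq:Q} we have $Q(\lambda)\le C\mu|\lambda|^\nu$, so we may assume $\mu>0$. By \eqref{eq:slice} and Definition \ref{def:balanced},
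\begin{equation}\label{eq:coefficient}
|\widehat F_y(\lambda)(\hat a)|\le\eta\,D_y^{r+1}\frac{|a|}{\omega(a)}\qquad\text{for regular }a\in\Lambda_y\cap\lambda^\perp .
\end{equation}

Let $n_i=\langle\lambda,e_i\rangle/2\pi$. The vectors $n_ie_j-n_je_i$ belong to $\Lambda_y$, span $\lambda^\perp$, and have length at most $CD_y^2|\lambda|$. So every point of $\lambda^\perp$ is within $CD_y^2|\lambda|$ of $\Lambda_y\cap\lambda^\perp$.

For a small $c\in(0,1/4)$ depending only on $r$ and $\#\Sigma$, the sets $\{|\alpha(\xi)|<2c|\alpha_\lambda|\}$ do not cover the unit sphere of $\lambda^\perp$, as their total measure is too small. Hence $\lambda^\perp$ contains a ball $B$ of radius $c$, centered at a unit vector, on which $|\alpha(\xi)|\ge c\mu$ for all $\alpha$.

Take $t=C_2D_y^2|\lambda|$ with $C_2$ large. Then $B\cap t^{-1}\Lambda_y$ is $c_1$-dense in $B$. By \eqref{eq:coefficient} and \eqref{eq:net}, the restriction of $\widehat F_y(\lambda)$ to $\lambda^\perp$ has norm at most $C\eta D_y^{r+1}t/\mu$. By \eqref{eq:split}, this norm equals $|\Sc(\lambda)\widehat F_y(\lambda)|$. Multiplying by $Q(\lambda)$ proves the lemma.
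\end{proof}

\begin{theorem}\label{th:flats}
If $f$ is $\eta$-balanced and $\|f\|_{C^{\nu+1}}\le1$, then $\|\Dc F\|_{C^0(Y)}\le C\eta^\theta$.
\end{theorem}

\begin{proof}
The function $\Dc F$ and its Lipschitz constant are bounded by $C$. Let $y$ be periodic and $R\ge1$. We apply \eqref{eq:smooth} to $\Dc F_y$, and estimate the Fourier series of $(\Dc F_y)*\vartheta_R$ by \eqref{eq:count} and Lemma \ref{lem:frequency}. The symbol of $\Dc$ vanishes at $\lambda=0$, so
\[
|\Dc F(y)|\le CR^{-1}+C\eta\,(D_yR)^rD_y^{r+3}R^{\nu+1}.
\]
Take $R=1/\rho$ and use Lemma \ref{lem:density}. For a fixed $\kappa'>0$ and all small $\rho$ we get
\[
\|\Dc F\|_{C^0}\le C\rho+C\eta\rho^{-\kappa'}.
\]
For small $\eta>0$ choose $\rho=\eta^{1/(\kappa'+1)}$, and for $\eta=0$ let $\rho\to0$. If $\eta$ is not small, the claim follows from $\|\Dc F\|_{C^0}\le C$.
\end{proof}

\section{Kernel description and injectivity result for the operator $I$}\label{sec:kernel}

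In this section we turn the information along flats into information on $M$.

\begin{theorem}[Stability]\label{th:stability}
For every $m\ge0$ there are an integer $N\ge2$ and $C,\theta>0$ with the following property. If $f$ is a solenoidal, $\eta$-balanced symmetric $m$-tensor field with $\|f\|_{C^N}\le1$, then
\[
\|f-\bar f\|_{C^0}\le C\eta^\theta .
\]
\end{theorem}

In the next two lemmas we assume that $\bar f=0$ and that $\|f\|_{C^N}\le1$ with $N$ large enough. We put $\beta=\|\Dc F\|_{C^0}$, and fix an open set $\Omega$ with compact closure in $\af^+$. For $\xi\in\Omega$, Theorem \ref{th:mixing} shows that the integrals
\[
u^+_\xi=-\int_0^\infty F(\,\cdot\,\exp t\xi)(\xi)\,dt,\qquad
u^-_\xi=\int_{-\infty}^0F(\,\cdot\,\exp t\xi)(\xi)\,dt
\]
converge in $H^{-s}(Y)$, and that $X_\xi u_\xi^\pm=F(\cdot)(\xi)$.

\begin{lemma}\label{lem:ray}
For $\xi\in\Omega$ we have $\|u_\xi^--u_\xi^+\|_{H^{-s}}\le C\beta^\theta$.
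\end{lemma}

\begin{proof}
Let $\vf\in C^\infty(Y)$ with $\|\vf\|_{H^s}\le1$, and put
\[
W(x)=\int_YF(y\exp x)\vf(y)\,dy .
\]
By Theorem \ref{th:mixing}, this is a Schwartz tensor field on $\af$, and $|W(x)|+|\Dc W(x)|\le Ce^{-c|x|}$ if $N\ge s+\nu$. Also $|\Dc W|\le\beta$. The geometric mean of the two bounds gives $\|\Dc W\|_{L^1}\le C\beta^{1/2}$. So the Fourier transform $\widehat W(\lambda)=\int e^{-\I\langle\lambda,x\rangle}W(x)\,dx$ satisfies
\[
|\widehat W(\lambda)|\le C,\qquad |Q(\lambda)\Sc(\lambda)\widehat W(\lambda)|\le C\beta^{1/2}.
\]

Let $0\ne\lambda\perp\xi$. Then $\widehat W(\lambda)(\xi)=(\Sc(\lambda)\widehat W(\lambda))(\xi)$ by \eqref{eq:split}. Moreover $|\alpha_\lambda|\ge|\alpha(\xi)|/|\xi|\ge c$, so $Q(\lambda)\ge c|\lambda|^\nu$. The pairing of $u_\xi^--u_\xi^+$ with $\vf$ is a Euclidean ray transform of $W$, and Fourier inversion gives
\[
\langle u_\xi^--u_\xi^+,\vf\rangle=\int_\Rb W(t\xi)(\xi)\,dt=\frac{1}{(2\pi)^{r-1}|\xi|}\int_{\xi^\perp}\widehat W(\lambda)(\xi)\,d\lambda .
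\]
Since $\nu>r-1$, its absolute value is at most
\[
C\int_{\xi^\perp}\min\{1,\beta^{1/2}|\lambda|^{-\nu}\}\,d\lambda\le C\beta^{(r-1)/(2\nu)} .
\]
The exponent is positive because $r\ge2$.
\end{proof}

\begin{lemma}\label{lem:transport}
There is a real function $u$ on $(Y/K_0)\times\Omega\subset TM$ such that, on this set,
\[
\|u\|_{C^2}\le C,\qquad \|Xu-f\|_{L^2}\le C\beta^\theta .
\]
\end{lemma}

\begin{proof}
Choose a basis $(Z_j)$ of $\gf$ with $[\xi,Z_j]=\alpha_j(\xi)Z_j$ for $\xi\in\af$, where $\alpha_j\in\Sigma\cup\{0\}$. For any smooth $\psi$ on $Y$,
\begin{equation}\label{eq:commute}
Z_j\big(\psi(\,\cdot\,\exp t\xi)\big)=e^{-t\alpha_j(\xi)}(Z_j\psi)(\,\cdot\,\exp t\xi).
\end{equation}
Fix an integer $l$ with $4l-s>2+\frac12\dim Y$, and put
\[
\Lc_+=1+\sum_{\alpha_j\in\Sigma^+\cup\{0\}}Z_j^{4l},\qquad
\Lc_-=\sum_{\alpha_j\in-\Sigma^+}Z_j^{4l},\qquad \Lc=\Lc_++\Lc_- .
\]
The operator $\Lc$ is elliptic and self-adjoint, and $\Lc\ge1$. Hence it is an isomorphism $H^{t+4l}(Y)\to H^t(Y)$ for every $t$. Define
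\begin{equation}\label{eq:u}
u_\xi=\Lc^{-1}(\Lc_+u_\xi^++\Lc_-u_\xi^-)=u_\xi^++\Lc^{-1}\Lc_-(u_\xi^--u_\xi^+).
\end{equation}

By \eqref{eq:commute}, the distribution $\Lc_+u_\xi^++\Lc_-u_\xi^-$ is the sum of $u_\xi^+$ and of the integrals
\[
\mp\int e^{-4lt\alpha_j(\xi)}(Z_j^{4l}F)(\,\cdot\,\exp t\xi)(\xi)\,dt .
\]
Each is taken over a half-line on which $t\alpha_j(\xi)\ge0$, so the exponential factor is at most one. A derivative in $\xi$ either fixes one index of the tensor, or produces a factor $t$ together with a constant or a derivative along $\af$. The $\xi$-derivatives of order at most two are therefore sums of integral moments, with weights $1$, $t$ and $t^2$, of the same form. They involve only components of $F$ and their derivatives of order at most $4l+2$ along elements of $\gf$. All these functions have mean zero.

If $N\ge s+4l+2$, Theorem \ref{th:mixing} bounds these moments in $H^{-s}$, uniformly for $\xi\in\Omega$. So $\xi\mapsto u_\xi$ is bounded in $C^2(\Omega;H^{4l-s}(Y))$. By Sobolev embedding, $u(y,\xi)=u_\xi(y)$ is bounded in $C^2(Y\times\Omega)$.

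The second expression in \eqref{eq:u} gives
\[
X_\xi u_\xi-F(\cdot)(\xi)=X_\xi\Lc^{-1}\Lc_-(u_\xi^--u_\xi^+).
\]
By Lemma \ref{lem:ray}, the right side is at most $C\beta^\theta$ in $H^{-s-1}(Y)$. The left side is bounded in $H^1(Y)$. Interpolation gives the $L^2$ estimate with a smaller $\theta$. Finally we average $u$ over $K_0$. This preserves both estimates, since $K_0$ commutes with $X_\xi$ and leaves $F$ invariant.
\end{proof}

The function $u$ is available only away from the singular directions. The next lemma allows us to discard them once and for all.

\begin{lemma}\label{lem:cutoff}
Let $S$ be the unit sphere of $\pp$. There is a smooth $K$-invariant function $\zeta$ on $S$, compactly supported in the set of regular vectors, such that
\[
\int_ST^2\big((n+2m-2)\zeta^2-|\nabla\zeta|^2\big)\ge\int_ST^2\qquad\text{for all real }T\in S^m(\pp).
\]
\end{lemma}

\begin{proof}
We have $\max_ST^2\le C\int_ST^2$ and $n+2m-2\ge2$. So it is enough to find $\zeta$ with values in $[0,1]$ for which $\int_S(1-\zeta^2+|\nabla\zeta|^2)$ is as small as we please.

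For small $\rho>0$ choose a smooth $\zeta_0:\Rb\to[0,1]$ which is $0$ for $t\le\rho^2$, is $1$ for $t\ge\rho$, and satisfies $|\zeta_0'(t)|\le C/(t|\log\rho|)$ for $t>0$. Define $\zeta$ on $S\cap\overline{\af^+}$ by $\zeta=\prod_{\alpha\in\Sigma^+}\zeta_0\circ\alpha$, and extend it by $K$-invariance. Then $\int_S(1-\zeta^2)\to0$ as $\rho\to0$.

The gradient of a $K$-invariant function at a point of $\af^+$ lies in $\af$. Such functions are integrated over $S\cap\af^+$ against a constant multiple of $\prod_{\alpha\in\Sigma^+}\alpha^{m_\alpha}$, where $m_\alpha\ge1$ are the root multiplicities. This density is at most $C\alpha$ for each $\alpha\in\Sigma^+$. Hence
\[
\int_S|\nabla\zeta|^2\le C\int_0^\infty\zeta_0'(t)^2\,t\,dt\le\frac{C}{|\log\rho|},
\]
which also tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stability}]
The field $f-\bar f$ is again solenoidal and $\eta$-balanced. After dividing it by a constant, we may therefore assume $\bar f=0$. By Theorem \ref{th:flats}, $\beta\le C\eta^\theta$.

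Extend $\zeta$ to $\pp\setminus\{0\}$ as a homogeneous function of degree zero. Fix a nonzero real $\psi\in C_c^\infty((1,2))$, and put $\chi(\xi)=\psi(|\xi|)\zeta(\xi)$. Being $K$-invariant, $\chi$ and $\zeta$ define functions of tangent vectors of $M$ that are invariant under parallel transport. In particular $\nh\chi=0$. Choose $\Omega$ so that $(Y/K_0)\times\Omega$ contains the support of $\chi$. Let $u$ be given by Lemma \ref{lem:transport}, and put $E=Xu-f$. All integrals below are over $TM$ unless stated otherwise.

Integrating by parts horizontally for $f$ and vertically for $E$, and using $\delta f=0$, we find
\[
\int\chi^2\langle\nh u,\nv Xu\rangle=-m\int\chi^2u\,\delta f-\int E\,\divv(\chi^2\nh u)\le C\|E\|_{L^2}.
\]
Now multiply \eqref{eq:pestov} by $\chi^2$ and integrate. The horizontal divergence drops out, and we get
\[
\int\chi^2|\nh u|^2-\int Xu\,\langle\nv(\chi^2),\nh u\rangle\le C\|E\|_{L^2}.
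\]
Since $\langle\xi,\nh u\rangle=Xu$, we have
\begin{align*}
Xu\,\langle\nv(\chi^2),\nh u\rangle
&=\frac{(\psi^2)'}{|\xi|}\zeta^2(Xu)^2+2\psi^2\zeta\,Xu\,\langle\nv\zeta,\nh u\rangle\\
&\le\Big(\frac{(\psi^2)'}{|\xi|}\zeta^2+\psi^2|\nv\zeta|^2\Big)(Xu)^2+\chi^2|\nh u|^2 .
\end{align*}
We insert this and replace $(Xu)^2$ by $f^2$, at a cost of $C\|E\|_{L^2}$. This gives
\[
\int\Big(-\frac{(\psi^2)'}{|\xi|}\zeta^2-\psi^2|\nv\zeta|^2\Big)f^2\le C\|E\|_{L^2}.
\]
Pass to polar coordinates in the fibers and integrate by parts in the radius. The left side becomes
\[
\int_1^2\psi(t)^2t^{n+2m-3}\,dt\ \int_{SM}f^2\big((n+2m-2)\zeta^2-|\nabla\zeta|^2\big),
\]
where $SM$ is the unit sphere bundle. By Lemma \ref{lem:cutoff}, $\|f\|_{L^2}^2\le C\|E\|_{L^2}\le C\eta^\theta$. Finally, $\|f\|_{C^0}\le C\|f\|_{L^2}^{2/(n+2)}$ because $\|f\|_{C^1}\le1$.
\end{proof}

\begin{theorem}[Kernel of $I$]\label{th:kernel}
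Let $f$ be a symmetric $m$-tensor field on $M$, with $m\ge0$.
\begin{enumerate}
\item If $If(\sigma)$ depends only on the free homotopy class of $\sigma$, then $f=\d v+\bar f$ for some smooth $v$.
\item We have $If=0$ if and only if $f$ is potential.
\item Let $1\le k\le m$. Then $f$ is $k$-potential if and only if $F_y$ is $k$-potential on $\Tb_y$ for every periodic $y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $f$ is $0$-balanced. Then so is the field $f^s$ in \eqref{eq:helmholtz}, and $\overline{f^s}=\bar f$. Theorem \ref{th:stability}, applied to a multiple of $f^s$, gives $f^s=\bar f$. Thus $f=\d v+\bar f$. This proves (1), whose hypothesis implies that $f$ is $0$-balanced.

If $If=0$, then (1) gives $\bar f(\hat a)=If(\sigma_{x,a})=0$ for all nonzero $a$ in a lattice of $\af$. Hence $\bar f=0$. The converse in (2) is clear.

For (3) we prove the following by induction on $k$: if $F_y=\d^kw_y+T_y$ on each $\Tb_y$, with $T_y$ constant, then $f=\d^kv+\bar f$ and $T_y=\bar f|_\af$. Such an $f$ is $0$-balanced, so $f=\d v_1+\bar f$. Averaging over $\Tb_y$ gives $T_y=\bar f|_\af$. This settles $k=1$.

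Let $k\ge2$, and let $V_y$ be the pull-back of $v_1$ to $\Tb_y$. Then $\d(V_y-\d^{k-1}w_y)=0$. On the Fourier side $\d$ is multiplication by $\I\langle\lambda,\xi\rangle$, so $V_y-\d^{k-1}w_y$ is constant. By induction $v_1=\d^{k-1}v+\bar v_1$, and therefore $f=\d^kv+\bar f$. Taking $T_y=0$ gives one implication of (3). The other holds because pull-back to a flat commutes with $\d$.
\end{proof}

\section{Rigidity results}\label{sec:rigidity}

We now prove the two nonlinear results.

\begin{theorem}[Marked length spectrum]\label{th:length}
There are an integer $N_0$ and $\ve_0>0$ with the following property. For every smooth metric $g$ on $M$ with $\|g-g_0\|_{C^{N_0}}<\ve_0$ there is a diffeomorphism $\phi$, isotopic to the identity, such that
\[
\|\phi^*g-g_0\|_{C^2}\le\sup_{\gamma\in\Gamma\setminus\{1\}}\Big|\frac{L_g(\gamma)}{L_{g_0}(\gamma)}-1\Big|^{2/3}.
\]
In particular, $L_g=L_{g_0}$ implies $\phi^*g=g_0$.
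\end{theorem}

\begin{theorem}[Metrics without conjugate points]\label{th:conjugate}
There are an integer $N_0$ and $\ve_0>0$ with the following property. Let $g$ be a smooth metric on $M$ without conjugate points, with $\|g-g_0\|_{C^{N_0}}<\ve_0$. Then there is a diffeomorphism $\phi$, isotopic to the identity, such that $\phi^*g$ is induced by a $G$-invariant metric on $\tM$. In particular $g$ is locally symmetric.
\end{theorem}

The $G$-invariant metrics are those obtained from $g_0$ by rescaling the irreducible factors of $\tM$. So if $G$ is simple, the conclusion of Theorem \ref{th:conjugate} is that $\phi^*g$ is a constant multiple of $g_0$.

\subsection{Required lemmas for the proofs of Theorems \ref{th:length} and \ref{th:conjugate}}
The first lemma is the usual solenoidal gauge, see \cite{CDS,GL}. We recall its proof, which uses no assumption on the geodesic flow.

\begin{lemma}\label{lem:gauge}
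Let $N_1\ge2$. If $\|g-g_0\|_{C^{N_1+1}}$ is small enough, there is a smooth diffeomorphism $\phi$, isotopic to the identity, such that $h=\phi^*g-g_0$ is solenoidal and $\|h\|_{C^{N_1}}\le C\|g-g_0\|_{C^{N_1+1}}$.
\end{lemma}

\begin{proof}
For a small vector field $V$ put $\phi_V(p)=\exp_pV(p)$. Let $\Psi(V,g)$ be the divergence of $g$ with respect to the metric $\phi_V^*g_0$. As $g_0$ is smooth, $\Psi$ is a smooth map from a neighborhood of $(0,g_0)$ in $C^{N_1+1,1/2}\times C^{N_1,1/2}$ to $C^{N_1-1,1/2}$. Differentiating the identity $\Psi(V,\phi_V^*g_0)=0$ shows that the derivative of $\Psi$ in $V$ at $(0,g_0)$ is $-2\delta\d$. This operator is elliptic and self-adjoint. Its kernel consists of Killing fields, which vanish by Bochner's theorem because the Ricci curvature of $g_0$ is negative.

The implicit function theorem gives $V$ with $\Psi(V,g)=0$ and $\|V\|_{C^{N_1+1,1/2}}\le C\|g-g_0\|_{C^{N_1+1}}$. By elliptic regularity $V$ is smooth. Take $\phi=\phi_V^{-1}$. Then $h=\phi^*(g-\phi_V^*g_0)$ has both required properties.
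\end{proof}

In the next two lemmas $y=\Gamma z$ is periodic and $a\in\Lambda_y$ is regular. We write $\gamma=\gamma_a$, $\ell=|a|$ and $\omega=\omega(a)$, and recall that $\ell\ge c$ and $\omega\le C$. Let $\Phi=\{z\exp(x)K:x\in\af\}$ be the corresponding flat in $\tM$, and let $\pi:\tM\to\Phi$ be the nearest point projection for $g_0$. For $p\in\tM$ with $\pi(p)=z\exp(x)K$ we put $\sigma_p=\sigma_{x,a}$.

\begin{lemma}\label{lem:variation}
Let $g=g_0+h$ with $\|h\|_{C^1}\le\ve\le1/2$. For every $p\in\tM$,
\begin{equation}\label{eq:variation}
\frac{L_g(\gamma)}{\ell}\le1+\frac12Ih(\sigma_p)\le\frac{d_g(p,\gamma p)}{\ell}+C\ve^{3/2}\frac\ell\omega .
\end{equation}
The constant $C$ is uniform when $g_0$ ranges over a compact set of $G$-invariant metrics.
\end{lemma}

\begin{proof}
The first inequality follows by computing the $g$-length of $\sigma_p$, since $\sqrt{1+t}\le1+t/2$. For the second, note that $|Ih|\le\ve$ and $d_g(p,\gamma p)\ge(1-\ve)\ell$. We may therefore assume that $d_g(p,\gamma p)\le(1+\ve)\ell$, and that $\sqrt\ve/\omega$ is smaller than any fixed constant. We choose the chamber $\af^+$ so that it contains $a$. Gradients and unmarked distances refer to $g_0$.

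\emph{Step 1: Busemann functions.} For $H\in\overline{\af^+}$, use the Iwasawa decompositions to define
\[
b_H^\pm(zu\exp(x)K)=\mp\langle H,x\rangle\quad(u\in U^\pm,\ x\in\af),\qquad B_H=b_H^++b_H^- .
\]
The function $b_H^\pm$ is $|H|$ times the Busemann function of the direction $\pm H$ in $\Phi$, see \cite{Eb96}. So it is smooth and convex, its gradient has length $|H|$, and its Hessian is bounded by $C|H|$. At points of $\Phi$, the eigenvalues of this Hessian in the normal directions are the numbers $\alpha(H)$, $\alpha\in\Sigma^+$.

The convex function $B_H$ vanishes on $\Phi$ together with its gradient, so $B_H\ge0$. It is invariant under $zAz^{-1}$, which is transitive on $\Phi$. Let $\varrho$ denote the distance to $\Phi$, and fix $H_0\in\af^+$. The normal Hessian of $B_{H_0}$ is positive definite, so convexity gives $B_{H_0}\ge c\min\{\varrho,\varrho^2\}$.

Now $B_H$ is linear in $H$, and $\hat a-c\omega H_0\in\overline{\af^+}$ for a small constant $c$. Hence $B_{\hat a}\ge c\omega B_{H_0}$. By convexity, $|\nabla B_{\hat a}|\ge B_{\hat a}/\varrho$ off $\Phi$. Writing $b^\pm=b_{\hat a}^\pm$, we conclude that
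\begin{equation}\label{eq:gradient}
|\nabla b^++\nabla b^-|\ge c\,\omega\min\{1,\varrho\}.
\end{equation}
We also have $b^\pm\circ\gamma=b^\pm\mp\ell$.

\emph{Step 2: locating the minimizer.} Let $q:[0,L]\to\tM$ be a $g$-minimizing curve from $p$ to $\gamma p$, parametrized by $g_0$-arc length. Then $\ell\le L\le(1+C\ve)\ell$, and
\begin{equation}\label{eq:energy}
\int_0^L|\dot q+\nabla b^+|^2\,dt=\int_0^L|\dot q-\nabla b^-|^2\,dt=2(L-\ell)\le C\ve\ell .
\end{equation}
So there is $t_0$ such that $|\nabla b^++\nabla b^-|\le C\sqrt\ve$ at $q(t_0)$. As $\sqrt\ve/\omega$ is small, \eqref{eq:gradient} gives $\varrho(q(t_0))\le C\sqrt\ve/\omega$.

Let $\sigma$ be any unit speed line in $\Phi$ with direction $\hat a$, so that $\dot\sigma=-\nabla b^+$. The first variation formula and the convexity of $b^+$ give
\[
\frac{d}{dt}\dist(q(t),\sigma(t))\le|\dot q(t)+\nabla b^+(q(t))|\qquad\text{for almost every }t .
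\]
By \eqref{eq:energy}, the integral of the right side over $[0,L]$ is at most $C\sqrt\ve\,\ell$. First take the line with $\sigma(t_0)=\pi(q(t_0))$. This gives $\varrho(p)=\varrho(q(L))\le C\sqrt\ve\,\ell/\omega$. Then take the line with $\sigma(0)=\pi(p)$, which is a lift of $\sigma_p$. For this line,
\begin{equation}\label{eq:close}
\dist(q(t),\sigma(t))\le C\sqrt\ve\,\ell/\omega\qquad\text{for }0\le t\le L .
\end{equation}

\emph{Step 3: comparing lengths.} The function $h(\nabla b^+,\nabla b^+)$ on $\tM$ has Lipschitz constant at most $C\ve$, and it equals $h(\dot\sigma,\dot\sigma)$ along $\sigma$. From \eqref{eq:energy}, \eqref{eq:close} and $L-\ell\le C\ve\ell$ we obtain
\[
\Big|\int_0^Lh(\dot q,\dot q)\,dt-\ell\,Ih(\sigma_p)\Big|\le C\ve^{3/2}\ell^2/\omega .
\]
On the other hand,
\[
d_g(p,\gamma p)=\int_0^L\sqrt{1+h(\dot q,\dot q)}\,dt\ge\ell+\frac12\int_0^Lh(\dot q,\dot q)\,dt-C\ve^2\ell .
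\]
These two estimates prove \eqref{eq:variation}. The constants involve only the roots, the bounds on the Busemann functions and the length of the shortest closed geodesic. They are therefore locally uniform in $g_0$.
\end{proof}

\begin{lemma}\label{lem:onto}
Suppose that $g$ has no conjugate points. For every $\tau>0$, the projection $\pi$ maps the set $\{p\in\tM:d_g(p,\gamma p)\le L_g(\gamma)+\tau\}$ onto $\Phi$.
\end{lemma}

\begin{proof}
The exponential maps of $(\tM,g)$ are diffeomorphisms. So all its geodesics minimize, and the function $d_\gamma(p)=d_g(p,\gamma p)$ is smooth. If $p$ is a critical point, the first variation formula shows that $\gamma$ translates the geodesic through $p$ and $\gamma p$. For every $p'\in\tM$ and $j\ge1$ we then have
\[
j\,d_\gamma(p)=d_g(p,\gamma^jp)\le2d_g(p,p')+j\,d_\gamma(p').
\]
Letting $j\to\infty$, we see that $L_g(\gamma)$ is the only critical value.

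The function $d_\gamma$ descends to $\Gamma_z\backslash\tM$, and it is proper there. Indeed, suppose $d_\gamma(p)\le R$, and write $p=\gamma'p'$ with $\gamma'\in\Gamma$ and $p'$ in a fixed compact set. Then $\gamma'^{-1}\gamma\gamma'$ lies in a finite set. So $\gamma'$ lies in finitely many cosets of the centralizer $\Gamma_z$.

It follows that the negative gradient flow of $d_\gamma$ moves the torus $\Gamma_z\backslash\Phi$ into $\{d_\gamma\le L_g(\gamma)+\tau\}$ in finite time. The map $\pi$ is continuous and $\Gamma_z$-equivariant. Composing the flow with $\pi$ gives a map of the torus to itself that is homotopic to the identity. Such a map has degree one, so it is onto.
\end{proof}

\subsection{Proof of Theorem \ref{th:length}}
Let $N$ be given by Theorem \ref{th:stability} for $m=2$. We choose $N_1>N$ below and put $N_0=N_1+1$. A diffeomorphism isotopic to the identity does not change $L_g$. By Lemma \ref{lem:gauge} we may therefore assume that $g=g_0+h$, where $h$ is solenoidal and $\|h\|_{C^{N_1}}\le C\ve_0\le1/2$. Put
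\[
\ve=\|h\|_{C^N},\qquad \tau=\sup_\gamma|L_g(\gamma)/L_{g_0}(\gamma)-1| .
\]
It is enough to prove $\ve\le\tau^{2/3}$. Suppose instead that $\tau<\ve^{3/2}$, and put $f=h/\ve$.

\smallskip\noindent\textbf{Bounds on the ray transform.}
Let $y$ be periodic and let $a\in\Lambda_y$ be regular. We use the first inequality in \eqref{eq:variation} for all $p$, and the second for a point $p$ realizing $L_g(\gamma_a)$. This gives
\begin{equation}\label{eq:min}
-2\sqrt\ve\le\min_xIf(\sigma_{x,a})\le C\sqrt\ve\,\frac{|a|}{\omega(a)} .
\end{equation}

\smallskip\noindent\textbf{The mean over a closed flat.}
Let $R\ge1$. Call $a\in\Lambda_y$ \emph{good} if it is not orthogonal to any $\lambda\in\Lambda_y^*$ with $0<|\lambda|\le R$. For good $a$, the average of $F_y*\vartheta_R$ along $\sigma_{x,a}$ is $\widehat F_y(0)$. Hence, by \eqref{eq:smooth},
\begin{equation}\label{eq:good}
|If(\sigma_{x,a})-\widehat F_y(0)(\hat a)|\le C/R\qquad\text{for all }x .
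\end{equation}

By \eqref{eq:count}, a good vector has to avoid at most $C(D_yR)^r$ hyperplanes. By a volume comparison, the closed $D_y$-neighborhoods of these hyperplanes cannot cover a ball of radius $C_3(D_yR)^rD_y$ if $C_3$ is large. A lattice point nearest to an uncovered point is good.

Fix a closed ball $B\subset\af^+$ centered at a unit vector, and take $t=C_4(D_yR)^rD_y$ with $C_4$ large. Then the points $a/t\in B$ with $a$ good are $c_1$-dense in $B$. These vectors satisfy $|a|/\omega(a)\le Ct$. From \eqref{eq:min}, \eqref{eq:good} and \eqref{eq:net} we get
\[
|\widehat F_y(0)|\le C/R+C\sqrt\ve\,R^rD_y^{r+1}.
\]
Put $\eta=\ve^{1/(2r+2)}$ and choose $R=1/\eta$. Then
\begin{equation}\label{eq:mean}
|\widehat F_y(0)|\le C\eta\,D_y^{r+1}.
\end{equation}

\smallskip\noindent\textbf{Conclusion.}
For every regular $a\in\Lambda_y$, the lower bound in \eqref{eq:min} gives $|If(\sigma_{x,a})|\le If(\sigma_{x,a})+4\sqrt\ve$. Hence
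\[
\int_{\Tb_y}|If(\sigma_{x,a})|\,dx\le\widehat F_y(0)(\hat a)+4\sqrt\ve\le C\eta\,D_y^{r+1}.
\]
Since $|a|/\omega(a)\ge c$, this and \eqref{eq:mean} show that $f$ is $C\eta$-balanced. Theorem \ref{th:stability} gives $\|f-\bar f\|_{C^0}\le C\eta^\theta$. For one fixed periodic point $y$, we also have
\[
|\bar f|\le|\widehat F_y(0)|+\|f-\bar f\|_{C^0}\le C\eta+C\eta^\theta .
\]
Thus $\|h\|_{C^0}\le C\ve^{1+\theta_1}$ for some $\theta_1>0$ that does not depend on $N_1$.

Choose $N_1$ so large that $(1+\theta_1)(1-N/N_1)\ge1+\theta_1/2$. By interpolation,
\begin{equation}\label{eq:final}
\ve=\|h\|_{C^N}\le C\|h\|_{C^0}^{1-N/N_1}\|h\|_{C^{N_1}}^{N/N_1}\le C\ve^{1+\theta_1/2}.
\end{equation}
As $0<\ve\le C\ve_0$, this is impossible for small $\ve_0$. \qed

\subsection{Proof of Theorem \ref{th:conjugate}}
As before, we may assume that $g=g_0+h$, with $h$ solenoidal and $\|h\|_{C^{N_1}}\le C\ve_0$. Write
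\[
g=g_1+h_1,\qquad g_1=g_0+\bar h,\qquad h_1=h-\bar h .
\]
Then $g_1$ is a $G$-invariant metric close to $g_0$. It is parallel for $g_0$, so it has the same connection, geodesics and flats. The field $h_1$ is solenoidal for $g_0$, and $\bar h_1=0$. We must show that $h_1=0$. Suppose that $\ve=\|h_1\|_{C^N}>0$.

Let $y$ be periodic and let $a\in\Lambda_y$ be regular. We apply Lemmas \ref{lem:variation} and \ref{lem:onto} with $g_1$ in place of $g_0$. Let $I_1$ be the ray transform of $g_1$. By Lemma \ref{lem:onto}, every $\sigma_{x,a}$ equals $\sigma_p$ for points $p$ with $d_g(p,\gamma_ap)$ arbitrarily close to $L_g(\gamma_a)$. So \eqref{eq:variation} gives
\[
0\le1+\frac12I_1h_1(\sigma_{x,a})-\frac{L_g(\gamma_a)}{L_{g_1}(\gamma_a)}\le C\ve^{3/2}\frac{|a|}{\omega(a)}\qquad\text{for all }x .
\]
Moreover $Ih_1(\sigma_{x,a})=g_1(\hat a,\hat a)\,I_1h_1(\sigma_{x,a})$, and the first factor is bounded and independent of $x$. Hence the oscillation of $x\mapsto Ih_1(\sigma_{x,a})$ is at most $C\ve^{3/2}|a|/\omega(a)$. It follows that $h_1/\ve$ is $C\sqrt\ve$-balanced.

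Theorem \ref{th:stability} now gives $\|h_1\|_{C^0}\le C\ve^{1+\theta/2}$. Also $\|h_1\|_{C^{N_1}}\le C\ve_0$. For $N_1$ large and $\ve_0$ small, the interpolation argument \eqref{eq:final} applied to $h_1$ gives a contradiction. Therefore $g=g_1$. \qed

\begin{remark}\leavevmode
\begin{itemize}
\item The hypotheses that $r\ge2$ and that $\Gamma$ is irreducible cannot simply be dropped from Theorem \ref{th:conjugate}. Small perturbations of a hyperbolic surface have no conjugate points, and neither do products of two such surfaces.
\item Theorems \ref{th:length} and \ref{th:conjugate} are local. We make no claim about metrics far from $g_0$.
\end{itemize}
\end{remark}

\end{document}
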